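# The Baker–Fel'dman refinement for linear forms in abelian logarithms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound from below linear forms with integer coefficients in logarithms of algebraic points of an abelian variety, at an archimedean or ultrametric place. The size $B$ of the coefficients enters only through a quotient $B'$, essentially $B^2$ divided by the height of one of the points. This is the abelian counterpart of the refinement found by Fel'dman and Baker for the multiplicative group. We deduce an effective approximation theorem on every semi-abelian variety, for a finitely generated subgroup and a moving target. It is linear in the height of the target, which is best possible. The proof replaces binomial polynomials by two expansions of one section, an integral one on the formal group and an entire one in theta functions.

*MSC:* 11J86 (11J89, 11G10). *Keywords:* abelian logarithms, Baker's method, effective approximation, moving target, formal group.

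## Notations and conventions

The absolute value $|\cdot|_v$ at a place $v$ of a number field $K$ extends a usual absolute value of $\mathbf Q$. We put $n_v=[K_v:\mathbf Q_v]/[K:\mathbf Q]$, and $\mathbf C_v$ is the completion of $\overline{K_v}$. The norm $\|\cdot\|_v$ of a vector is the largest absolute value of its coordinates. The Weil height of a projective point is $h(x)=\sum_v n_v\log\|x\|_v$, and $h^*=\max\{1,h\}$.

The height $h(\mathsf V)$ of a subspace $\mathsf V\subset\overline{\mathbf Q}^N$ is that of its Plücker coordinates, with hermitian norms at the archimedean places. A subspace and its annihilator have the same height [BG, §2.8].

Algebraic groups are embedded in projective space with origin $(1:0:\dots:0)$. The distance from $x$ to the origin is
$$\mathrm d_v(x)=\max_{j\ge1}|x_j|_v\Big/\max_{j\ge0}|x_j|_v .$$

## 1. Introduction

This text extends to abelian varieties the refinement of Baker's theory known as "$B'$".

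Fix non-zero algebraic numbers $\alpha_1,\dots,\alpha_r$, a place $v$ of $\overline{\mathbf Q}$ and an integer $D$. There is an effective constant $c$ such that
$$\log\big|\alpha\,\alpha_1^{m_1}\cdots\alpha_r^{m_r}-1\big|_v\ \ge\ -c\,h^*(\alpha)\log\Big(e+\frac{\max|m_j|}{h^*(\alpha)}\Big)\tag{1}$$
for every $\alpha\neq0$ of degree at most $D$ and all integers $m_j$ for which the product is not $1$. This goes back to Fel'dman [Fe] and Baker [Ba]. In this form it follows from [W2], [Yu] and Liouville's inequality; see [Bu, Theorems 1.1 and 1.3].

The denominator $h^*(\alpha)$ is what gives the effective improvement of Liouville's exponent. The same linear dependence on $h^*(\alpha)$ is the main feature of the work of Bombieri and Cohen [Bo, BC]. Bugeaud's survey [Bu] describes many other uses.

Measures for elliptic and abelian logarithms have been given by Philippon and Waldschmidt [PW], David [Da], David and Hirata-Kohno [DH] and Gaudron [G1, G2], among others. None of these has such a denominator. The best dependence on the heights of the points is that of [G2]. Under a non-torsion hypothesis, it bounds the proximity of a point $\gamma$ of a finitely generated group to a target $\xi$ by $c\,h^*(\xi)(\log(e+h(\gamma)))^{\kappa}$. See also [Me, Proposition 4.7] for a fixed target. To our knowledge, an inequality of type (1) was missing even for elliptic curves. We prove the following.

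**Theorem 1.1.** *Let $\mathcal G$ be a semi-abelian variety over a number field $k$, with abelian quotient of dimension $g$. Let $\Gamma\subset\mathcal G(k)$ be a finitely generated subgroup of rank $r\ge1$, let $v$ be a place of $\bar k$, and let $D\geq1$. There is a constant $c$, effectively computable from these data and generators of $\Gamma$, with the following property. If $\xi\in\mathcal G(\bar k)$ satisfies $[k(\xi):\mathbf Q]\le D$ and $\gamma\in\Gamma\setminus\{\xi\}$, then*
$$\log \mathrm d_v(\gamma-\xi)\ \ge\ -c\,h^*(\xi)\Big(\log\Big(e+\frac{h(\gamma)}{h^*(\xi)}\Big)\Big)^{r+2g+2}.$$

In particular, for $0<\epsilon\le1$ and with $c'$ independent of $\epsilon$,
$$\log\mathrm d_v(\gamma-\xi)\ge-\epsilon\,h(\gamma)-c'\big(\log(e/\epsilon)\big)^{r+2g+2}h^*(\xi).\tag{2}$$
We expect that the exponent $r+2g+2$ can be replaced by $1$, as in (1). We do not prove this.

### 1.1. General data

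Let $A$ be an abelian variety of dimension $g\ge1$ over a number field $k$. Let $g_0$ be the least dimension of a non-zero abelian subvariety of $A_{\bar k}$. We embed $A$ in $\mathbf P^\nu$ by the complete linear system of $L$, the fourth power of a symmetric ample line bundle. This embedding is projectively normal. The Néron–Tate height $\hat h$ differs from $h$ by a bounded function.

Choose local parameters $t=(t^{(1)},\dots,t^{(g)})$ at the origin, defined over $k$. Let $\mathbf y(t)=(1,y_1(t),\dots,y_\nu(t))$ be the expansion of the coordinates, and $t\oplus t'$ the formal group law. These series are algebraic. By Eisenstein's theorem, after dividing $t$ by a suitable integer, **they have coefficients in $\mathcal O_k$**. So does the series $[b](t)$ of multiplication by any $b\in\mathbf Z$. The forms $\mathrm dt^{(j)}$ identify $\operatorname{Lie}A$ with $k^g$, and the formal exponential is $\mathbf e(z)=z+\cdots$.

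At an archimedean place, the exponential map of $A$ is represented by a vector $\Theta=(\theta_0,\dots,\theta_\nu)$ of entire theta functions such that
$$\theta_0(0)=1,\qquad \Theta=\theta_0\cdot(\mathbf y\circ\mathbf e)\ \text{ near }0,\qquad \big|\log\|\Theta(z)\|\big|\le c(1+\|z\|^2).\tag{3}$$

At a place above a prime $\ell$, we put $\Theta=\mathbf y\circ\mathbf e$, so that $\theta_0=1$. The invariant derivations $\partial/\partial z^{(j)}$ preserve $\mathcal O_k[[t]]$, so the coefficient of $z^\tau$ in $\theta_j$ lies in $\frac1{\tau!}\mathcal O_k$. Hence $\Theta$ converges on the ball $\|z\|\le\ell^{-2}$. It satisfies $\|\Theta(z)\|=1$ there and represents an injective homomorphism $\exp$.

Finally, let $K\supset k$ be a number field of degree $D$ over $\mathbf Q$, embedded in $\mathbf C_{v_0}$ for a place $v_0$. If $v_0$ is ultrametric, $\ell$ is its residue characteristic. Let $n\ge2$ and $b_1,\dots,b_n\in\mathbf Z$, with $b_n\ne0$.

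**Convention.** Unless stated otherwise, $c$ is an effectively computable positive number that depends only on $k$, $A$, the embedding, the parameters $t$, $n$ and $\ell$. Its value may change from line to line.

### 1.2. Results

**Theorem 1.2.** *Let $u_1,\dots,u_n\in\mathbf C_{v_0}^g$, with $\|u_i\|\le\ell^{-3}$ if $v_0$ is ultrametric. Suppose that $p_i=\exp u_i\in A(K)$ for all $i$. Choose real numbers $a_i\ge\max\{1,D\hat h(p_i),\|u_i\|^2\}$ and put*
$$B'=\max\Big\{e,\ \max_{i<n}\Big(\frac{b_n^2}{a_i}+\frac{b_i^2}{a_n}\Big)\Big\}.$$
*If $\Lambda=b_1u_1+\dots+b_nu_n$ is not zero, then*
$$\log\|\Lambda\|\ \ge\ -c\,a_1\cdots a_n\,(D\log B')^{n+1}\big(D\log(eD)\big)^{1/g_0}.$$

For simple $A$, this has the shape of the bound in [G2] (with the free radius parameter fixed), but with $B'$ in place of $\max|b_i|$. The next statement does not mention logarithms.

**Theorem 1.3.** *Let $p_1,\dots,p_n\in A(K)$ and $h_i\ge\max\{1,\hat h(p_i)\}$. Put $B''=\max\{e,\ b_n^2,\ \max_{i<n}b_i^2/h_n\}$. If $q=\sum b_ip_i$ is not zero, then*
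$$\log\mathrm d_{v_0}(q)\ge-c\,h_1\cdots h_n(\log B'')^{n+2g+1},$$
*where $c$ also depends on $D$. If $v_0$ is ultrametric, the exponent can be taken to be $n+1$.*

Here are two consequences for an elliptic curve $E/\mathbf Q$ in Weierstrass form.

**Corollary 1.4.** *Let $\mathcal S$ be a finite set of primes, $m\ge1$ and $\epsilon>0$. There is a constant $c$, computable from $E$, $\mathcal S$, $m$, $\epsilon$ and generators of $E(\mathbf Q)$, with the following property. Let $\mathsf F$ be a binary form of degree $m$ with integer coefficients of absolute value at most $\mathsf H$. Let $a/b$, in lowest terms, be the abscissa of a point of $E(\mathbf Q)$. If $\mathsf F(a,b)\ne0$, then*
$$|\mathsf F(a,b)|\prod_{\ell\in\mathcal S}|\mathsf F(a,b)|_\ell\ \ge\ (2\mathsf H)^{-c}\max\{|a|,|b|\}^{m-\epsilon}.$$

**Corollary 1.5.** *There is a constant $c=c(E)$ with the following property. Let $\xi\in E(\mathbf Q)$, $m\ge2$, and let $\vartheta$ be the abscissa of a point $Q\neq0$ with $mQ=\xi$. Put*
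$$\mu=c\,h^*(\xi)\big(\log(e+m^2/h^*(\xi))\big)^5 .$$
*Then $|\vartheta-a/b|\ge C\max\{|a|,|b|\}^{-\mu}$ for every rational $a/b\ne\vartheta$, with an effective $C=C(E,\xi,m)>0$.*

The degree of $\vartheta$ is in general $m^2$. We have $\mu\le\epsilon m^2$ as soon as $h^*(\xi)/m^2$ is smaller than a constant depending only on $E$ and $\epsilon$. This is an elliptic analogue of Bombieri's theorem on roots of high order [Bo].

**Remarks 1.6.**

1) The term $h^*(\xi)$ in (2) is optimal for small $\epsilon$. Take $E/\mathbf Q$ of positive rank and $\gamma\in E(\mathbf Q)$ of large height, staying away from $E[2]$ in $E(\mathbf R)$. Approximate $x(\gamma)$ within $2/N$ by a different fraction of denominator $N\approx e^{h(\gamma)}$. This gives a point $\xi$ of degree at most $2$ with $-\log\mathrm d_\infty(\gamma-\xi)\gg h(\gamma)\gg h^*(\xi)$.

2) Theorem 1.1 fails for the additive group: take $\Gamma=\mathbf Z[\sqrt2]$ and $\xi=0$.

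3) Ineffective statements close to (2) are the subject of Vojta's theorem on moving targets [Vo]. The introduction of [Me] also reports a recent announcement, by OpenAI, of an effective form of Vojta's conjecture for points of bounded degree. That would imply Corollary 1.4 and improve Corollary 1.5. It has an error term $\epsilon h+O_\epsilon(1)$, and we see no way to deduce the logarithmic bounds of Theorems 1.1–1.3 from it. It is not used here.

## 2. A few words on the proof of Theorem 1.2

On $\mathbf G_{\mathrm m}$, Fel'dman replaces the derivatives $(bl)^\tau$ of $e^{blz}$ by the coefficients $\binom{bl}{\tau}$ of $(1+t)^{bl}$. These are integers, and their size is about $(e|bl|/\tau)^\tau$. When a point has large height, the corresponding degree $l$ is much smaller than $\tau$. This produces the denominator in (1).

On $A$, the series $\mathbf y([b](t))$ is still integral. But it has poles at distance about $1/|b|$ from the origin, so its coefficients grow like $|b|^\tau$. The vector $\Theta(bz)$ has no poles, but its coefficients have factorial denominators.

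We use the first expansion at the finite places and the second at the infinite places. They have the same first non-zero coefficients, and they give the same exterior product of vanishing conditions. This use of the formal group, including its use to bound the height of a linear system, is due to Gaudron in the rational case [G2]. The underlying change of variables goes back to Chudnovsky.

The gain comes from the archimedean estimate. We parametrize the subgroup $\sum b_ix_i=0$ by an explicit homomorphism and apply Cauchy's inequality on a polydisc whose radius depends only on $B'$. On this polydisc the $i$-th argument may be as large as $\sqrt{a_i}$. This costs nothing, because the $i$-th degree is at most proportional to $1/a_i$. The extrapolation must then avoid coordinates on the subgroup, which would bring back a factor $\log a_i$.

The remaining steps follow the form of Baker's method given in [PW], with an additive factor and an absolute Siegel lemma as in [G2].

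## 3. Preparations

### 3.1. Reduction and additional data

It suffices to prove Theorem 1.2 when $A$ is geometrically simple. Indeed, over a fixed extension of $k$ there is an isogeny $(\pi_j):A\to\prod A_j$ onto a product of geometrically simple varieties, each of dimension at least $g_0$. In the ultrametric case, multiply the $\pi_j$ by a fixed power of $\ell$. Then $\mathrm d\pi_j$ preserves the ball of radius $\ell^{-3}$ and commutes with the exponentials on it. For some $j$ we have $0<\|\mathrm d\pi_j(\Lambda)\|\le c\|\Lambda\|$. Apply the simple case to the vectors $\mathrm d\pi_j(u_i)$, with $a_i$ multiplied by a constant $\geq1$. This does not increase $B'$.

From now until the end of §4, $A$ is geometrically simple. Put
$$G=A^n,\qquad p=(p_1,\dots,p_n),\qquad d=ng+1 .$$
Let $\beta:G\to A$ be the map $x\mapsto\sum b_ix_i$, and $H$ the identity component of its kernel. The Lie algebra of $\mathbf G_{\mathrm a}\times H$ is
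$$W=\Big\{(w_0,w_1,\dots,w_n):\ \sum_{i\ge1}b_iw_i=0\Big\}.$$

### 3.2. Parameters and choice of a subgroup

Let $C_0$ be an integer constant, large compared with all the constants $c$ below. None of those depends on $C_0$. Put
$$\mathfrak b=\lceil\log B'\rceil,\qquad \mathfrak a=D\mathfrak b,\qquad \mathfrak d=D\log(eD),\qquad X=\big\lceil C_0^{6n}\mathfrak a^{n-1}\mathfrak d^{1/g}a_1\cdots a_n\big\rceil,$$
$$S_0=C_0\mathfrak a,\qquad S=C_0^3\mathfrak a,\qquad T=C_0^6\mathfrak aX,\qquad U=S_0T,\qquad V=\frac U{C_0D}.$$
Thus
$$T\mathfrak b=V,\qquad S^2X=DV=U/C_0.\tag{4}$$
Since $U=C_0^7\mathfrak a^2X$, it suffices to refute the assumption
$$0<\|\Lambda\|\le e^{-C_0U},\tag{5}$$
which we now make.

Define the degrees
$$D_0=\lfloor U/(C_0^2\mathfrak d)\rfloor,\qquad D_i=\lfloor X/a_i\rfloor\quad(1\le i<n).$$
They are positive integers. The number $\sigma=S_0\min\{1,T/D_0\}$ satisfies $1\le\sigma\le2C_0^2\mathfrak d$.

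It remains to choose $D_n$. For an integer $y\ge1$, let $\deg_y$ be the degree with respect to $L^{D_1}\boxtimes\dots\boxtimes L^{D_{n-1}}\boxtimes L^y$. If $G'\subset G$ is an abelian subvariety, $\deg_yG'$ is a non-zero homogeneous polynomial of degree $\dim G'$ in $D_1,\dots,D_{n-1},y$. Its coefficients are non-negative integers and its partial degrees are at most $g$. In particular $\deg_yG=c_G(D_1\cdots D_{n-1}y)^g$ with a constant $c_G\ge1$. Put
$$\mathcal R(y)=\min_{G'\subset H}\ T^{\dim H-\dim G'}\,\frac{\deg_yG'}{\deg_yG},$$
the minimum being taken over all abelian subvarieties of $H_{\bar k}$.

**Lemma 3.1.** *There is an integer $D_n$ with $1\le D_n\le X/a_n$ and $2^{-g}<C_0\sigma\mathcal R(D_n)\le1$.*

*Proof.* Take $y=\lfloor X/a_n\rfloor$ and $G'=0$. Then
$$\mathcal R(y)^{1/g}\le 2^na_1\cdots a_n\,T^{n-1}X^{-n}\le2^nC_0^{-6}\mathfrak d^{-1/g},$$
so $C_0\sigma\mathcal R(y)\le1$. Let $D_n$ be the least positive integer with this property.

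As $b_n\neq0$, the projection $H\to A^{n-1}$ is finite. So for $G'\subset H$, the polynomial $\deg_yG'$ contains a monomial $\prod_{i<n}D_i^{e_i}$ not involving $y$. We have $\sum_{i<n}(g-e_i)=\dim H-\dim G'$ and $D_i\le T$. Hence $\mathcal R(1)\ge1/c_G$, and therefore $D_n\ge2$.

Finally, $\mathcal R(y)\ge2^{-g}\mathcal R(y-1)$ for $y\ge2$. The minimality of $D_n$ gives the lower bound. ∎

We now write $\mathcal L$, $\deg$ and $\mathcal R$ for the line bundle, the degree and the minimum at $y=D_n$. Let $\widetilde G\subset H$ attain this minimum. Note that
$$D_i\le D_ia_i\le X\qquad(1\le i\le n).\tag{6}$$

### 3.3. The space of polynomials

For $0\le j\le D_0$, write $j=j'\mathfrak b+j''$ with $0\le j''<\mathfrak b$. Following Fel'dman and Matveev (see [W2]), put
$$\Delta_j(Z)=\binom Z{\mathfrak b}^{j'}\binom Z{j''}.$$
This polynomial has degree $j$. Let $m_0=\operatorname{lcm}(1,\dots,\mathfrak b)$, so that $m_0\le3^{\mathfrak b}$. For $1\le i\le\mathfrak b$ we have
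$$\binom{m_0Z}i=\pm\frac{m_0Z}i\prod_{0<i'<i}\Big(1-\frac{m_0Z}{i'}\Big)\in\mathbf Z[Z].$$
Vandermonde's identity then gives
$$\Delta_j(s+m_0Z)\in\mathbf Z[Z]\qquad(s\in\mathbf Z).\tag{7}$$
Over $\mathbf C$ we have $|\Delta_j(Z)|\le e^{j+\mathfrak b}(1+|Z|/\mathfrak b)^j$. Over $\mathbf C_\ell$ we have $|\Delta_j(Z)|\le\ell^{2j}$ for $|Z|\le\ell$. By the choice of $D_0$,
$$|\Delta_j(Z)|\le e^{cV}\qquad\text{for }|Z|\le17dS\text{ in }\mathbf C,\text{ and for }|Z|\le\ell\text{ in }\mathbf C_\ell.\tag{8}$$

By projective normality, $H^0(G,\mathcal L)$ has a basis of monomials of multidegree $(D_1,\dots,D_n)$. Let $\mathcal E$ be the $\overline{\mathbf Q}$-vector space with basis the products of these monomials by the $\Delta_j$. Norms and heights on $\mathcal E$ and its dual refer to this basis. The dimension is
$$N=(D_0+1)\deg G/(ng)!,$$
and $\log N\le cV$.

The *order of $P\in\mathcal E$ at $s$* is its order of vanishing along $W$ at the point $(s,sp)$ of $\mathbf G_{\mathrm a}\times G$.

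### 3.4. Rank of a linear system

**Lemma 3.2.** *The elements of $\mathcal E$ of order at least $2dT$ at $s=0,\dots,S_0-1$ form a subspace $\mathsf V$ of codimension $\rho\le N/2$.*

*Proof.* Let $\lambda=\dim H-\dim\widetilde G$. The conormal bundle of $sp+\widetilde G$ in $sp+H$ is trivial of rank $\lambda$, and $\dim H^0(sp+\widetilde G,\mathcal L)\le\deg\widetilde G$. So at most $(2dT)^\lambda\deg\widetilde G$ conditions force a section of $\mathcal L|_{sp+H}$ to vanish to order $2dT$ along $sp+\widetilde G$, and hence at $sp$.

The jets of order $<2dT$ in the variable $Z$ have rank $\min\{D_0+1,2dT\}$. The jets along $W$ factor through the tensor product of these two jet maps. Thus
$$\rho\le S_0\min\{D_0+1,2dT\}(2dT)^\lambda\deg\widetilde G\le c\,\sigma\mathcal RN\le cN/C_0 .\qquad∎$$

### 3.5. Multiplicity estimate

**Lemma 3.3.** *Every non-zero $P\in\mathcal E$ has order at most $dT$ at some integer $s$ with $0\le s\le dS$.*

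*Proof.* Suppose not, and put $\Sigma=\{(s,sp):0\le s\le S\}$. Philippon's zero estimate [Ph, Théorème 2.1] gives a connected algebraic subgroup $G^\flat\subsetneq\mathbf G_{\mathrm a}\times G$ such that
$$T^{\operatorname{codim}_W(W\cap\operatorname{Lie}G^\flat)}\ \operatorname{card}\big((\Sigma+G^\flat)/G^\flat\big)\ \deg G^\flat\le c\,D_0\deg G .$$
Here $\deg G^\flat$ is taken with respect to $\mathcal O(D_0)\boxtimes\mathcal L$.

The group $G^\flat$ is $\mathbf G_{\mathrm a}\times G'$ or $0\times G'$, with $G'$ an abelian subvariety of $G$. Put $\lambda'=\dim H-\dim(H\cap G')$. In the first case $G'\ne G$ and
$$T^{\lambda'}\operatorname{card}\big((\Sigma+G^\flat)/G^\flat\big)\deg G'\le c\deg G.\tag{9}$$
In the second case the cardinality is $S+1$, and
$$T^{\lambda'+1}S\deg G'\le c\,D_0\deg G.\tag{10}$$

Suppose that $G'\not\subset H$. Since $A$ is simple, $\beta(G')=A$, so $\lambda'=\operatorname{codim}G'$. By (6), $\deg G\le cX^{\lambda'}\deg G'$. Then (9) gives $T\le cX$, and (10) gives $TS\le cD_0$. Both are false.

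So $G'\subset H$. By (5) and the injectivity of $\exp$ near $0$, we have $\beta(sp)=\exp(s\Lambda)\ne0$ for $1\le s\le S$. The cardinality in (9) is therefore also $S+1$. Each of (9) and (10) now yields $S\min\{1,T/D_0\}\mathcal R\le c$, that is, $C_0^2\sigma\mathcal R\le c$. This contradicts Lemma 3.1. ∎

### 3.6. Absolute Siegel lemma and interpolation

**Lemma 3.4** (David–Philippon [DP, §4.2], after Zhang; see also [G2]). *A subspace $\mathsf V\subset\overline{\mathbf Q}^N$ of dimension $m\ge1$ contains a non-zero vector of height at most $h(\mathsf V)/m+\log m$.*

Write $\mathsf M(f,R)$ for the maximum of $|f|$ on the disc $|\zeta|\le R$. Recall that $U=S_0T$.

**Lemma 3.5.** *Let $f$ be analytic on the closed disc of radius $R$. Suppose that $|f^{(j)}(m)/j!|\le\eta$ for all integers $0\le m<S_0$ and $0\le j<T$.*

(a) *Over $\mathbf C$, if $r\ge2S_0$ and $R=4r$, then $\mathsf M(f,r)\le2^{1-U}\mathsf M(f,R)+5(9r/S_0)^U\eta$.*

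(b) *Over $\mathbf C_\ell$, if $R=\ell$, then $\mathsf M(f,1)\le\max\{\ell^{-U}\mathsf M(f,\ell),\ \ell^{2U}\eta\}$.*

*Proof.* Part (a) is Waldschmidt's interpolation lemma [W1], in the form recalled in [G2].

For (b), put $Q=\prod_{m<S_0}(\zeta-m)^T$. Weierstrass division gives $f=Qf_1+f_2$, with $f_2$ a polynomial of degree $<U$ and $\mathsf M(Qf_1,\ell)\le\mathsf M(f,\ell)$. Hence $\mathsf M(Qf_1,1)\le\ell^{-U}\mathsf M(f,\ell)$.

Let $Q_m=Q/(\zeta-m)^T$. Then $f_2=\sum_mQ_mg_m$, where $g_m$ is the Taylor polynomial of $f/Q_m$ at $m$ of degree $<T$. For $j<T$, the $j$-th Taylor coefficient of $1/Q_m$ at $m$ has absolute value at most
$$|m!(S_0-1-m)!|_\ell^{-T}S_0^{\,j}\le\ell^{2U}.$$
So $\mathsf M(f_2,1)\le\ell^{2U}\eta$. ∎

## 4. Proof of Theorem 1.2

We construct an element of $\mathsf V$ of small height and show that one of its Taylor coefficients violates the product formula.

### 4.1. Two expansions

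Fix a finite complete system of addition laws on $A$. These are tuples $\mathbf A$ of bihomogeneous forms, of a common bidegree $(\delta,\delta)$, with coefficients in $\mathcal O_k$. At each pair of points, every tuple is either zero or a system of coordinates of the sum, and at least one tuple is non-zero.

Let $0\le s\le dS$. Choose coordinates $\mathbf x_{i,s}\in K^{\nu+1}$ of $sp_i$ and a law $\mathbf A_{i,s}$ that does not vanish at $(sp_i,0)$. Put
$$M_{s,v}=\prod_{i=1}^n\|\mathbf x_{i,s}\|_v^{\delta D_i}.$$
By (4) and (6),
$$\sum_vn_v\log M_{s,v}=\delta\sum_iD_ih(sp_i)\le c\sum_iD_i(1+S^2a_i/D)\le cV.\tag{11}$$

Let $\mathbf t=(t_0,\dots,t_{n-1})$ and $\mathbf z=(z_0,\dots,z_{n-1})$. Here $t_0$ and $z_0$ are single variables, and the other entries are $g$-tuples. Define
$$\varphi(\mathbf t)=\big(m_0t_0,\ [b_n](t_1),\dots,[b_n](t_{n-1}),\ [-b_1](t_1)\oplus\dots\oplus[-b_{n-1}](t_{n-1})\big),$$
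$$\psi(\mathbf z)=\big(m_0z_0,\ b_nz_1,\dots,b_nz_{n-1},\ -b_1z_1-\dots-b_{n-1}z_{n-1}\big),$$
with components numbered from $0$ to $n$. The map $\psi$ is a linear isomorphism onto $W$.

For $P\in\mathcal E$, define linear forms $J_{s,\tau}$, with coefficients in $K$, by
$$P\Big(s+m_0t_0,\ \big(\mathbf A_{i,s}(\mathbf x_{i,s},\mathbf y(\varphi_i(\mathbf t)))\big)_{1\le i\le n}\Big)=\sum_\tau J_{s,\tau}(P)\,\mathbf t^\tau.\tag{12}$$
At a place $v$, define linear forms $J^v_{s,\tau}$ over $\mathbf C_v$ by
$$P\Big(s+m_0z_0,\ \big(\mathbf A_{i,s}(\mathbf x_{i,s},\Theta(\psi_i(\mathbf z)))\big)_{1\le i\le n}\Big)=\sum_\tau J^v_{s,\tau}(P)\,\mathbf z^\tau.\tag{13}$$

One passes from (12) to (13) in two steps. First substitute $t_0=z_0$ and $t_i=\mathbf e(z_i)$, which is tangent to the identity. Then multiply by $\prod_i\theta_0(\psi_i(\mathbf z))^{\delta D_i}$, whose constant term is $1$. Neither step depends on $P$. Therefore
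$$J^v_{s,\tau}-J_{s,\tau}\ \in\ \sum_{|\tau'|<|\tau|}\mathbf C_v\,J_{s,\tau'}.\tag{14}$$
The two series have the same order, which is the order of $P$ at $s$.

### 4.2. Ultrametric and archimedean estimates of the Taylor coefficients

**Proposition 4.1.** *Let $0\le s\le dS$ and $|\tau|\le2dT$. If $v$ is ultrametric, then $\|J_{s,\tau}\|_v\le M_{s,v}$. If $v$ is archimedean, then $\|J^v_{s,\tau}\|_v\le M_{s,v}e^{cV}$.*

*Proof.* Let $P$ be an element of the basis of $\mathcal E$. The first bound follows from (7) and from the integrality of the coefficients of $\mathbf y$, $\varphi$ and the $\mathbf A_{i,s}$.

For the second, consider the polydisc $\|\mathbf z\|\le3^{-\mathfrak b}$. Its radius is at most $B'^{-1/2}$. By the definition of $B'$, on this polydisc
$$|\psi_0(\mathbf z)|\le1,\qquad\|\psi_i(\mathbf z)\|\le n\sqrt{a_i}\quad(1\le i\le n).\tag{15}$$
The left side of (13) is entire. By (3), (6) and (8), it is bounded on the polydisc by
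$$e^{cV}M_{s,v}\exp\Big(c\sum_iD_ia_i\Big)\le M_{s,v}e^{cV}.$$
Cauchy's inequality adds a factor $3^{\mathfrak b|\tau|}\le3^{2dV}$. ∎

### 4.3. Construction of the auxiliary polynomial

**Proposition 4.2.** *There is a non-zero $P\in\mathsf V$ with $h(P)\le cV$.*

*Proof.* The annihilator of $\mathsf V$ is spanned by the $J_{s,\tau}$ with $s<S_0$ and $|\tau|<2dT$. List these forms by non-decreasing $|\tau|$, and keep each one that is not a combination of its predecessors. We obtain a basis $(J_{s_j,\tau_j})_{1\le j\le\rho}$ of the annihilator. By (14), at every place $v$,
$$\bigwedge_jJ_{s_j,\tau_j}=\bigwedge_jJ^v_{s_j,\tau_j}.$$
We estimate the left side at the ultrametric places. At the archimedean places we apply Hadamard's inequality to the right side. Proposition 4.1 and (11) give
$$h(\mathsf V)\le\rho\,(cV+\tfrac12\log N)\le c\rho V .$$
By Lemma 3.2, $\dim\mathsf V\ge N/2\ge\rho$. Lemma 3.4 concludes the proof. ∎

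Fix this $P$ and a number field $K'\supset K$ containing its coefficients. By Lemma 3.3, the order of $P$ at some $s\le dS$ is at most $dT$. Choose $\tau$, of length equal to this order, such that
$$\alpha=J_{s,\tau}(P)\ne0 .$$
By (14), $\alpha=J^v_{s,\tau}(P)$ at every place $v$ of $K'$. Proposition 4.1 gives
$$|\alpha|_v\le\|P\|_vM_{s,v}\quad(v\nmid\infty),\qquad|\alpha|_v\le\|P\|_vM_{s,v}e^{cV}\quad(v\mid\infty).\tag{16}$$

### 4.4. Extrapolation

**Proposition 4.3.** *At every place $v$ of $K'$ above $v_0$, we have $|\alpha|_v\le\|P\|_vM_{s,v}e^{-U/2}$.*

*Proof.* Embed $K'$ in $\mathbf C_{v_0}$ over $K$ so as to induce $v$. Put
$$F(w)=P\big(w_0,\Theta(w_1),\dots,\Theta(w_n)\big).$$
Let $F_\tau(w)$ be the coefficient of $\mathbf z^\tau$ in $F(w+\psi(\mathbf z))$. Put
$$\mathbf u=(1,u_1,\dots,u_n),\qquad\tilde{\mathbf u}=\mathbf u-(0,\dots,0,\Lambda/b_n)\in W .$$
We have $|b_n|_v^{-1}\le|b_n|\le(a_1B')^{1/2}\le e^U$. So (5) gives
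$$\varepsilon:=\|\mathbf u-\tilde{\mathbf u}\|\le e^{-(C_0-1)U}.$$

*Step 1: from $\alpha$ to $F_\tau$.* Near $z=0$,
$$\mathbf A_{i,s}(\mathbf x_{i,s},\Theta(z))=\chi_i(z)\,\Theta(su_i+z)$$
with $\chi_i$ analytic and $\chi_i(0)\neq0$. Compare norms at $z=0$, using (3) or $\|\Theta\|=1$. This gives $|\chi_i(0)|\le\|\mathbf x_{i,s}\|_v^\delta e^{cS^2a_i}$. Since $\alpha$ is a coefficient of lowest order in (13),
$$|\alpha|_v=|F_\tau(s\mathbf u)|\prod_i|\chi_i(0)|^{D_i}\le M_{s,v}\,e^{cU/C_0}\,|F_\tau(s\mathbf u)|.\tag{17}$$

*Step 2: growth.* Define a polydisc $\mathcal D$ as follows.

- If $v_0$ is archimedean, it is given by $|w_0|\le16dS$ and $\|w_i\|\le16dS\sqrt{a_i}$.
- If $v_0$ is ultrametric, it is given by $|w_0|\le\ell$ and $\|w_i\|\le\ell^{-2}$.

We claim that $|F_\tau|\le M$ on $\mathcal D$, where $M=\|P\|_ve^{cU/C_0}$.

In the archimedean case, let $w\in\mathcal D$ and $\|\mathbf z\|\le3^{-\mathfrak b}$. By (3), (6), (8) and (15),
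$$|F(w+\psi(\mathbf z))|\le N\|P\|_v\,e^{cV+cS^2X}.$$
In the ultrametric case, $w+\psi(\mathbf z)\in\mathcal D$ for $\|\mathbf z\|\le\ell^{-2}$, and $|F|\le\|P\|_ve^{cV}$ on $\mathcal D$. In both cases, Cauchy's inequality in $\mathbf z$ and (4) prove the claim.

*Step 3: approximate zeros.* Put $f(\zeta)=F_\tau(\zeta\tilde{\mathbf u})$. Take $R=8dS$ in the archimedean case and $R=\ell$ in the ultrametric case. Then $\zeta\tilde{\mathbf u}\in\mathcal D$ for $|\zeta|\le R$, so $\mathsf M(f,R)\le M$.

Let $0\le m\le dS$ be an integer and $|\zeta|\le1$. The ball centred at $(m+\zeta)\tilde{\mathbf u}$, of radius $1$ or $\ell^{-2}$ according to the case, lies in $\mathcal D$. Schwarz's lemma on this ball gives
$$\big|f(m+\zeta)-F_\tau(m\mathbf u+\zeta\tilde{\mathbf u})\big|\le cMS\varepsilon.\tag{18}$$

Now let $m<S_0$. The function $F$ vanishes to order at least $2dT$ along $W$ at $m\mathbf u$. As $|\tau|\le dT$ and $\tilde{\mathbf u}\in W$, the function $\zeta\mapsto F_\tau(m\mathbf u+\zeta\tilde{\mathbf u})$ vanishes to order at least $T$ at $0$. By (18) and Cauchy's inequality, Lemma 3.5 applies to $f$ with $\eta=cMS\varepsilon$.

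*Step 4: conclusion.* Apply Lemma 3.5, with $r=2dS$ in the archimedean case. Then use (18) with $m=s$ and $\zeta=0$. We get
$$|F_\tau(s\mathbf u)|\le M\big(2^{1-U}+(cC_0^2)^US\varepsilon\big)\le2^{2-U}M,$$
because $C_0$ is large. Since $\log2>1/2$, the proposition follows from (17). ∎

### 4.5. End of the proof

The places of $K'$ above $v_0$ have total weight $n_{v_0}\ge1/D$. Apply the product formula to $\alpha$, using (11), (16) and Propositions 4.2 and 4.3:
$$0=\sum_vn_v\log|\alpha|_v\le cV-\frac U{2D}=\Big(c-\frac{C_0}2\Big)V<0 .$$
So (5) is impossible, and Theorem 1.2 is proved. ∎

## 5. Proofs of the other statements

In this section the constants depend on the data allowed in each statement.

### 5.1. Theorem 1.3

We may assume that $\mathrm d_{v_0}(q)$ is smaller than any prescribed constant. Then $q=\exp z$ with $0<\|z\|\le c\,\mathrm d_{v_0}(q)$.

Suppose that $v_0$ is archimedean. Fix a basis $\omega_1,\dots,\omega_{2g}$ of the period lattice, and choose logarithms $u_i$ of the $p_i$ with $\|u_i\|\le c$. Then
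$$z=\sum_jm_j\omega_j+\sum_ib_iu_i,\qquad m_j\in\mathbf Z,\quad|m_j|\le c\max_i|b_i| .$$
Apply Theorem 1.2 to these $n+2g$ logarithms, with $u_n$ last. Take the parameter $ch_i$ for $u_i$ and a constant for each $\omega_j$. The resulting $B'$ is at most $cB''$, which gives the result.

Suppose that $v_0$ is ultrametric. The image under $\exp$ of the ball of radius $\ell^{-3}$ meets the compact group $A(K_{v_0})$ in an open subgroup. Only finitely many fields $K_{v_0}$ occur for a given $D$. So there is an integer $m$, with $1\le m\le c$, such that $mp_i=\exp u_i$ and $\|u_i\|\le\ell^{-3}$ for all $i$. By the injectivity of $\exp$, we have $\sum b_iu_i=mz\ne0$. Since $\|mz\|\le\|z\|$, Theorem 1.2 with $a_i=ch_i$ concludes the proof. ∎

### 5.2. Theorem 1.1

After a finite extension of $k$, the kernel $\mathbb T$ of the projection $\pi:\mathcal G\to A$ onto the abelian quotient is a split torus. We use the standard inequalities (see [Se])
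$$h^*(x\pm y)\le c\,(h^*(x)+h^*(y)),\qquad h^*(mx)\le c\,m^2h^*(x)\ \ (m\neq0),\qquad h^*(\pi x)\le c\,h^*(x).$$
We may assume that $\mathrm d_v(\gamma-\xi)$ is small.

Choose $\gamma_1,\dots,\gamma_{r'}\in\Gamma$, with $r'\le r$, lifting a basis of $\pi(\Gamma)$ modulo torsion. Choose also a finite subset of $\Gamma$ lifting the torsion of $\pi(\Gamma)$. There is an element
$$\gamma'=\gamma_0+\sum_ib_i\gamma_i,$$
with $\gamma_0$ in this finite set, such that $\pi\gamma'=\pi\gamma$. The Néron–Tate form is positive definite, so $b_i^2\le c\,\hat h(\pi\gamma)$.

*First case: $\pi\gamma\ne\pi\xi$.* Apply Theorem 1.3, with $n=r+1$, to
$$\pi(\gamma-\xi)=\sum_ib_i\,\pi\gamma_i-\pi(\xi-\gamma_0),$$
inserting zero terms if $r'<r$. Take $b_n=-1$ and $h_n=c\,h^*(\xi)$. Then $B''\le c\,(1+h(\gamma)/h^*(\xi))$. Since $\mathrm d_v(\pi(\gamma-\xi))\le c\,\mathrm d_v(\gamma-\xi)$, the result follows.

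*Second case: $\pi\gamma=\pi\xi$.* Now $b_i^2\le c\,h^*(\xi)$, so $h^*(\gamma')\le c\,h^*(\xi)$. The points $\xi''=\xi-\gamma'$ and $\gamma''=\gamma-\gamma'$ lie in $\mathbb T$, and
$$h^*(\xi'')\le c\,h^*(\xi),\qquad h^*(\gamma'')\le c\,(h(\gamma)+h^*(\xi)).$$
Choose a coordinate character $\chi$ of $\mathbb T$ with $\chi(\gamma''-\xi'')\ne1$. Using a fixed basis of $\chi(\Gamma\cap\mathbb T)$ modulo torsion, write $\chi(\gamma'')=\zeta\prod\alpha_j^{m_j}$, with $\zeta$ a root of unity in $k$. Then $|m_j|\le c\,h^*(\gamma'')$. We have
$$|\chi(\gamma''-\xi'')-1|_v\le c\,\mathrm d_v(\gamma-\xi),$$
and (1) with $\alpha=\zeta/\chi(\xi'')$ gives the result. ∎

To deduce (2), put $x=h(\gamma)/h^*(\xi)$ and $\kappa=r+2g+2$. If $x\ge c''\epsilon^{-2}$ with $c''$ large, then $c(\log(e+x))^\kappa\le\sqrt x\le\epsilon x$. Otherwise $c(\log(e+x))^\kappa\le c'(\log(e/\epsilon))^\kappa$.

### 5.3. The corollaries

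Let $\operatorname{dist}_v$ be the chordal distance on $\mathbf P^1$. The inverse image of the diagonal under $x\times x:E^2\to(\mathbf P^1)^2$ is the sum of the diagonal and the antidiagonal. By the functoriality of local heights [BG, Chapter 2],
$$\operatorname{dist}_v\big(x(Q_1),x(Q_2)\big)\ge c^{-1}\,\mathrm d_v(Q_1-Q_2)\,\mathrm d_v(Q_1+Q_2).\tag{19}$$

*Proof of Corollary 1.4.* Write the roots of $\mathsf F$ in $\mathbf P^1$ as $x(\xi_1),\dots,x(\xi_m)$. The points $\xi_j$ have degree at most $2m$, and $h^*(\xi_j)\le c\log(2\mathsf H)$. Write $a/b=x(\gamma)$. For $v\in\mathcal S\cup\{\infty\}$ we have $\|\mathsf F\|_v\ge1/\mathsf H$. Factoring $\mathsf F$ over $\mathbf C_v$ therefore gives
$$|\mathsf F(a,b)|_v\ge(c\mathsf H)^{-1}\|(a,b)\|_v^m\prod_j\operatorname{dist}_v\big(x(\gamma),x(\xi_j)\big).$$
We have $\gamma\ne\pm\xi_j$. Apply (19), then (2) with $\epsilon$ divided by a large constant, and multiply over $v$. If $E(\mathbf Q)$ is finite, Liouville's inequality replaces (2). ∎

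*Proof of Corollary 1.5.* Choose a point $p_1$ of degree at most $2$ with abscissa $a/b$. Then $\hat h(p_1)\le c\log(2\max\{|a|,|b|\})$. Only finitely many fractions, all computable, satisfy $mp_1=\pm\xi$, and we discard them. By (19) and the inequality $\mathrm d_\infty(mx)\le cm\,\mathrm d_\infty(x)$,
$$|\vartheta-a/b|\ge(cm^2)^{-1}\,\mathrm d_\infty(mp_1-\xi)\,\mathrm d_\infty(mp_1+\xi).$$
Apply Theorem 1.3 to each factor, with $n=2$, $g=1$, $(b_1,b_2)=(m,\mp1)$ and $h_2=c\,h^*(\xi)$. ∎
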